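\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Rt}{\mathbb{R}^{2}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ut}{\widetilde u}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\avv}[1]{\left\langle\!\left\langle #1\right\rangle\!\right\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Confinement of planar vorticity below the exponent one quarter}
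\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We bound the growth of the support of a nonnegative, bounded, compactly supported vorticity evolving under the two-dimensional Euler equations. Up to logarithmic factors, the classical bound on its diameter is $t^{1/4}$. We prove the bound $t^{1/5+\eps}$ for every initial vorticity that is invariant under a rotation of order at least three, with no assumption of smallness or smoothness. For data without symmetry, we show that any power-law cancellation in the time averages of the quadrupole moment lowers the exponent $1/4$. The proof corrects a radial weight by a two-point solution of a cell equation, and controls the remaining flux of energy by an induction on scales.
\end{abstract}

\section{Introduction}\label{sec:intro}

An isolated vortex in a planar flow tends to shed thin filaments, which wind around its core and may drift away from it. When the vorticity has one sign, the conservation laws keep most of it near the center for all time. They do not say how far the outermost filament can travel. Estimating this distance is the confinement problem for ideal fluids. The problem is delicate because a very small amount of vorticity determines the size of the support, while the motion of the core is in general unknown.

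We consider the Euler equations in vorticity form,
\begin{equation}\label{eq:Euler}
\partial_t\w+u\cdot\nabla\w=0,
\qquad
u=\frac1{2\pi}K\star\w,
\qquad
K(x)=\frac{x^\perp}{\abs x^2},
\end{equation}
where $x^\perp=(-x_2,x_1)$. The initial vorticity $\w_0\not\equiv0$ is nonnegative, bounded, and compactly supported. By Yudovich's theorem \cite{Yu}, there is a unique global solution with bounded vorticity, and it is transported by an area-preserving flow. The circulation, the center, and the moment of inertia,
\[
m=\int\w\,dx,
\qquad
c=\frac1m\int x\,\w\,dx,
\qquad
\mathcal I=\int\abs{x-c}^2\w\,dx,
\]
are conserved. We are interested in the radius
\[
\cR(t):=\max\{\abs{x-c}:x\in\supp\w(t)\}.
\]

Marchioro \cite{Ma94} proved that $\cR(t)\lesssim t^{1/3}$ for large $t$. Iftimie, Sideris, and Gamblin \cite{ISG} improved this to
\begin{equation}\label{eq:ISG}
\cR(t)\lesssim(t\log t)^{1/4},
\end{equation}
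and Serfati \cite{Se} independently obtained the same exponent. It has remained an open question whether the exponent $1/4$ can be lowered.

This exponent corresponds to a radial velocity of size $R^{-3}$ at distance $R$ from the center, and there are two separate sources of such a velocity. The first is the quadrupole moment of the core. The second is the outlying vorticity, which we call the halo. The moment of inertia allows a circulation of order $R^{-2}$ at distance $R$, and this circulation induces a velocity of order $R^{-3}$ on that scale. A rotational symmetry of order at least three removes the first source. It leaves the second one intact, because no moment of order higher than two is conserved.

In this paper, we show that the second source is weaker by almost a full power of $R$ once it is integrated in time. This lowers the exponent to $1/5+\eps$ for all data with such a symmetry. For general data, it shows that only the quadrupole moment can produce faster growth.

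\subsection{Related results}

The sign condition is essential. Without it, the diameter of the support can grow linearly \cite{ISG}, and Zbarsky \cite{Zb} constructed three patches of mixed signs that separate like $t^{1/2}$. For vorticity of one sign, Lopes Filho and Nussenzveig Lopes \cite{LL} extended Marchioro's bound to unbounded data. Confinement was studied in exterior domains by Iftimie, Lopes Filho, and Nussenzveig Lopes \cite{ILL}, and on the infinite cylinder by Choi and Denisov \cite{CD}. We refer to \cite{DE} for a survey of the long-time behavior of planar ideal flows. In the plane, we know of no earlier bound with an exponent below $1/4$ for the class of symmetric data considered here.

After a change of scale, confinement becomes a question about the lifetime of a concentrated vortex. Marchioro and Pulvirenti \cite{MP93} introduced an iteration on the circulation outside nested discs in order to justify the point-vortex model. Butt\`a and Marchioro \cite{BM} and Donati and Iftimie \cite{DI} found configurations that remain concentrated for a negative power of the core size. A recent account of this iteration, applied to vortex rings, is given in \cite{DHLM}. We use a finite iteration of the same kind in Section~\ref{sec:closure}.

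Our starting point comes from the theory of viscous vortices. In his justification of the vortex--wave system on arbitrary finite time intervals, Nguyen \cite{Ng} adds to a radial weight $\mathsf p_0$ a multiple of the solution $q$ of the cell equation
\begin{equation}\label{eq:Nguyen-cell}
v^G\cdot\nabla q=-\Sigma\xi\cdot\nabla\mathsf p_0 .
\end{equation}
Here $v^G$ is the velocity of the vortex and $\Sigma$ is the ambient strain. The rotation of the vortex, acting on $q$, cancels the transport of $\mathsf p_0$ by the strain. This device builds on work of Gallay \cite{Ga} and of Donati and Gallay \cite{DG}. We apply it to the strain that the halo exerts on itself. The corrector then depends on two points, and the cell equation is resonant when they lie on the same circle. Symmetrization removes this resonance, as it does for the correction terms of the $I$-method \cite{CKSTT}. The resulting corrector is singular on the diagonal, and the main new estimate of this paper controls the error caused by that singularity.

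\subsection{Main result}

We identify $\Rt$ with $\mathbb C$ and define the complex quadrupole moment
\[
Q(t):=\int(x-c)^2\,\w(x,t)\,dx .
\]

\begin{theorem}\label{thm:main}
Let $\w_0\not\equiv0$ be nonnegative, bounded, and compactly supported, and let $\w$ be the solution of \eqref{eq:Euler}. Assume that, for some $\sigma\in[\frac12,1]$ and $C_0>0$,
\begin{equation}\label{eq:Q-hyp}
\abs{\int_t^{t'}Q(\tau)\,d\tau}\le C_0(1+t'-t)^{\sigma},
\qquad 0\le t\le t'.
\end{equation}
Then, for every $\eps>0$, there is $C>0$ such that
\begin{equation}\label{eq:main}
\cR(t)\le C(1+t)^{\frac1{6-2\sigma}+\eps},
\qquad t\ge0.
\end{equation}
In particular, if $\w_0$ is invariant under the rotation by $2\pi/k$ about some point, for an integer $k\ge3$, then, without any further hypothesis,
\begin{equation}\label{eq:main-sym}
\cR(t)\le C(1+t)^{\frac15+\eps},
\qquad t\ge0.
\end{equation}
\end{theorem}

Since $\abs Q\le\mathcal I$, condition \eqref{eq:Q-hyp} always holds with $\sigma=1$, and \eqref{eq:main} then gives the classical exponent up to $\eps$. Every $\sigma<1$ improves on \eqref{eq:ISG}. For example, the exponent is $1/5+\eps$ if $Q$ has a bounded primitive, or if $\abs{Q(t)}\lesssim(1+t)^{-1/2}$.

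The theorem does not decide whether $1/4$ can be lowered for all data, since we cannot verify \eqref{eq:Q-hyp} with $\sigma<1$ in general. We also do not claim that $1/5$ is optimal, and our proof gives no further gain for $k\ge4$.

\subsection{Outline of the proof}

We measure lengths in units of a large radius $R$, and time in units of the rotation time at that radius. The vorticity becomes a probability density with second moment $\delta^2$, where $\delta$ is proportional to $1/R$. In these units, \eqref{eq:ISG} gives confinement for times of order $\delta^{-2}$, up to a logarithm. In the symmetric case, we must reach $\delta^{-3+\eps}$.

Suppose that the circulation outside the unit disc is at most $\mu\le\delta^2$. We estimate the circulation outside a larger disc through a radial weight $W$. A direct estimate bounds the time derivative of $\int W\w$ by $\mu\delta^2$. Our aim is to replace this rate by $\mu\delta^{3-\eps}$.

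\paragraph{Cancellation of the radial transport.}
The halo rotates with angular velocity close to $\abs x^{-2}$. We solve a two-point version of \eqref{eq:Nguyen-cell} for this rotation and add the solution to $\int W\w$. This cancels all of the radial transport except the part due to $Q$. The regular part of the corrector produces errors of size $\mu\delta^3$. Its singular part is a localized interaction energy of the halo.

\paragraph{The flux of energy.}
The localized energy changes through a flux that is cubic in the vorticity. At a given time, the direct bound for this flux is no better than $\mu\delta^2$, because the halo may contain small, dense, rapidly turning clusters. However, the flux through a circle is small when little vorticity lies near that circle. Moreover, the time-integrated fluxes through two nearby circles differ only by the energy stored or produced between them.

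\paragraph{Induction on scales.}
Circles with little vorticity nearby always exist, but each of them keeps this property only for a short time. We therefore change the circle repeatedly, on a finite hierarchy of widths between $\delta^4$ and $\delta$. Narrow circles must be changed more often, but each change costs proportionally less. The total cost gives the required bound.

\paragraph{Organization of the paper.}
Section~\ref{sec:rescaled} states the rescaled result and decomposes the velocity. Section~\ref{sec:weight} constructs the corrected weight, and Section~\ref{sec:flux} estimates the flux of energy. Section~\ref{sec:closure} iterates the resulting inequality and proves Theorem~\ref{thm:main}.

\paragraph{Notation.}
We write $D_r$ for the open disc of radius $r$ centered at the origin. The dot denotes the Euclidean scalar product, whereas $x^2$ and $y/x$ are complex operations. For functions of one or two points, we set
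\[
\av f:=\int f(x)\w(x,t)\,dx,
\qquad
\avv g:=\iint g(x,y)\w(x,t)\w(y,t)\,dx\,dy .
\]
We put $L:=\log(1/\delta)$. From Section~\ref{sec:rescaled} on, the constants $C$ and those implicit in $\lesssim$ depend only on the parameters $A$, $B$, and $\eps$ introduced there. The number $\delta$ is always small in terms of these parameters.

\section{The rescaled problem and the velocity field}\label{sec:rescaled}

\subsection{Confinement of a concentrated vortex}

From now on, we absorb the factor $2\pi$ into the time variable and consider
\begin{equation}\label{eq:rescaled}
\partial_t\w+u\cdot\nabla\w=0,
\qquad u=K\star\w .
\end{equation}
We assume that $\supp\w_0\subset D_1$ and that
\begin{equation}\label{eq:normalization}
0\le\w\le B\delta^{-2},
\qquad
\av1=1,
\qquad
\av x=0,
\qquad
\av{\abs x^2}\le\delta^2 .
\end{equation}
The conditions \eqref{eq:normalization} are propagated by the equation. We also assume that $Q=\av{x^2}$ satisfies, for some $\gamma\in[2,3]$,
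\begin{equation}\label{eq:Q-rescaled}
\abs{\int_t^{t'}Q(\tau)\,d\tau}\le B\delta^\gamma,
\qquad 0\le t\le t'\le t+1 .
\end{equation}

\begin{theorem}\label{thm:rescaled}
Let $B\ge1$ and $0<\eps<1$. There exist $A>1$ and $\delta_0>0$ such that, if $0<\delta\le\delta_0$, every solution satisfying the assumptions above obeys
\[
\supp\w(t)\subset D_A,
\qquad 0\le t\le\delta^{\eps-\gamma}.
\]
\end{theorem}

The proof is a continuity argument. Until Section~\ref{sec:iteration}, we work on an interval $[0,T]$ on which
\begin{equation}\label{eq:standing}
\supp\w(t)\subset\overline{D_A},
\qquad
\int_{\abs x\ge1}\w(x,t)\,dx\le\mu,
\end{equation}
where $\mu$ is a number with $\delta^8\le\mu\le\delta^2$. All time intervals below are contained in $[0,T]$.

We will differentiate integrals of kernels $g$ that are $C^1$ off the diagonal and satisfy $\abs g+\abs{\nabla g}\le C(1+\abs{x-y}^{-1})$ on bounded sets. Since $u$ and $\w$ are bounded, the Lagrangian representation and Fubini's theorem show that $\avv g$ is Lipschitz in time, with
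\begin{equation}\label{eq:transport}
\frac d{dt}\avv g=\avv{\bigl(u(x)\cdot\nabla_x+u(y)\cdot\nabla_y\bigr)g}
\end{equation}
for almost every $t$.

\subsection{Decomposition of the velocity}

Fix a radial function $G_0$, smooth away from the origin, which equals $\log\abs x$ for $\abs x\le\frac12$ and vanishes for $\abs x\ge1$. Set $K_0:=\nabla^\perp G_0$ and $K_1:=K-K_0$. The field $K_1$ is smooth with bounded derivatives, and it equals $K$ outside $D_1$. Define
\[
\ut:=u-K,
\qquad
\psi:=G_0\star\w,
\qquad
v:=\nabla^\perp\psi=K_0\star\w,
\qquad
b:=K_1\star\w-K_1 .
\]
Then $\ut=v+b$ outside $D_1$. Since $K_0$ is odd, every bounded vector field $\Phi$ satisfies
\begin{equation}\label{eq:symmetrization}
\av{v\cdot\Phi}=\frac12\avv{\bigl(\Phi(x)-\Phi(y)\bigr)\cdot K_0(x-y)} .
\end{equation}

\begin{lemma}\label{lem:halo}
For $\abs x\ge2$,
\begin{equation}\label{eq:log-bound}
\int_{\abs{x-y}\le1}\bigl(1+\abs{\log\abs{x-y}}\bigr)\w(y)\,dy\lesssim L\mu,
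\qquad
\int_{\abs y\ge1}\frac{\w(y)}{\abs{x-y}}\,dy\lesssim\frac{\mu^{1/2}}\delta .
\end{equation}
Moreover,
\begin{equation}\label{eq:b-bound}
\|b\|_{W^{1,\infty}}\lesssim\delta^2 .
\end{equation}
If $\phi$ vanishes on $D_2$ and $\nabla\phi\in W^{1,\infty}$, then
\begin{equation}\label{eq:halo-test}
\abs{\av{\ut\cdot\nabla\phi}}\lesssim\mu\delta^2\,\|\nabla\phi\|_{W^{1,\infty}} .
\end{equation}
\end{lemma}

\begin{proof}
The first integral involves only points with $\abs y\ge1$. The region $\abs{x-y}\ge\delta^6$ contributes $O(L\mu)$. The remaining region contributes $O(L\delta^{10})$ by the bound on $\w$, and $\delta^{10}\le\mu$. For the second integral, split at $\abs{x-y}=\delta\mu^{1/2}$.

Since $\av1=1$ and $\av x=0$,
\[
b(x)=\int\bigl[K_1(x-y)-K_1(x)+DK_1(x)y\bigr]\w(y)\,dy .
\]
Taylor's formula and $\av{\abs x^2}\le\delta^2$ give \eqref{eq:b-bound}. The contribution of $b$ to \eqref{eq:halo-test} is therefore admissible. For the contribution of $v$, apply \eqref{eq:symmetrization} to $\Phi=\nabla\phi$. The integrand is $O(\|\nabla^2\phi\|_{L^\infty})$, and it vanishes unless both points lie outside $D_1$. This gives a factor $\mu^2\le\mu\delta^2$.
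\end{proof}

Inside the core, $u$ need not be close to $K$. The next lemma shows that this does not matter for test functions that vanish to fifth order at the center.

\begin{lemma}\label{lem:core}
Let $\phi\in C^2(\overline{D_A})$ satisfy $\abs{\nabla\phi(x)}\le\abs x^4$ and $\abs{\nabla^2\phi(x)}\le\abs x^3$. Then
\begin{equation}\label{eq:core-test}
\abs{\av{\ut\cdot\nabla\phi}}\lesssim\delta^3 .
\end{equation}
\end{lemma}

\begin{proof}
Using again $\av1=1$ and $\av x=0$, we write
\[
\av{\ut\cdot\nabla\phi}
=\avv{\nabla\phi(x)\cdot\bigl[K(x-y)-K(x)+DK(x)y\bigr]} .
\]
If $\abs y\le\abs x/2$, the bracket is $O(\abs y^2\abs x^{-3})$, so the integrand is $O(\abs x\abs y^2)$. If $\abs y\ge2\abs x$, the bracket is $O(\abs y\abs x^{-2})$, so the integrand is $O(\abs x^2\abs y)$. In the remaining region, the last two terms of the bracket again contribute $O(\abs x^2\abs y)$. This region is symmetric in $(x,y)$, so its first term may be replaced by
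\[
\tfrac12\bigl(\nabla\phi(x)-\nabla\phi(y)\bigr)\cdot K(x-y)=O(\abs x^3)=O(\abs x^2\abs y).
\]
The result follows from $\av{\abs x}\av{\abs x^2}\le\delta^3$.
\end{proof}

\section{Construction of the corrected weight}\label{sec:weight}

\subsection{The radial weight}

Fix a smooth radial function $W$ with $0\le W\le1$, equal to $0$ for $\abs x\le6$ and to $1$ for $\abs x\ge7$. Write $\nabla W(x)=a(x)x$. The function $a$ is radial and supported in $6\le\abs x\le7$.

Let $\Omega(x):=\abs x^{-2}$, and let $\partial_\theta:=x^\perp\cdot\nabla_x$ be the angular derivative in the first variable. On functions of $(x,y)$ that are invariant under simultaneous rotations, the transport by the point vortex is
\begin{equation}\label{eq:D-def}
\cD:=K(x)\cdot\nabla_x+K(y)\cdot\nabla_y
=\bigl(\Omega(x)-\Omega(y)\bigr)\partial_\theta .
\end{equation}
For $x\ne0$ and $y\ne x$, define
\begin{equation}\label{eq:Gamma-S}
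\Gamma(x,y):=\log\abs{1-\frac yx}+\re\Bigl(\frac yx+\frac{y^2}{2x^2}\Bigr),
\qquad
S(x,y):=\im\frac{y^3}{x^2(x-y)} .
\end{equation}
The function $\Gamma$ is invariant under simultaneous rotations and reflections. It vanishes to third order at $y=0$, and differentiation gives $S=-\partial_\theta\Gamma$.

\begin{lemma}\label{lem:radial}
For every $x$,
\begin{equation}\label{eq:radial}
u(x)\cdot\nabla W(x)=a(x)\int S(x,y)\w(y)\,dy+\im\bigl(Q\,a(x)x^{-2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
x\cdot K(x-y)=\im\frac y{x-y}=\im\frac yx+\im\frac{y^2}{x^2}+S(x,y).
\]
Multiply by $a(x)\w(y)$, integrate in $y$, and use $\av x=0$.
\end{proof}

\subsection{The localized energy}

For a smooth radial function $\beta$ that vanishes on $D_5$, define the localized energy, its production by the differential rotation, and its flux:
\begin{equation}\label{eq:EPF}
\begin{aligned}
E[\beta]&:=\tfrac12\avv{\beta(x)G_0(x-y)},\\
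P[\beta]&:=\tfrac12\avv{\beta(x)\bigl(K(x)-K(y)\bigr)\cdot\nabla G_0(x-y)},\\
F[\beta]&:=\tfrac12\avv{\bigl(\ut(x)\cdot\nabla_x+\ut(y)\cdot\nabla_y\bigr)\bigl[\beta(x)G_0(x-y)\bigr]} .
\end{aligned}
\end{equation}
All three quantities are linear in $\beta$.

\begin{lemma}\label{lem:energy}
One has
\begin{equation}\label{eq:energy-balance}
\frac d{dt}E[\beta]=P[\beta]+F[\beta],
\qquad
\abs{E[\beta]}+\abs{P[\beta]}\lesssim L\mu\av{\abs\beta}.
\end{equation}
Consequently, on every time interval $I$ of length at most one,
\begin{equation}\label{eq:storage}
\abs{\int_IF[\beta]\,dt}\lesssim L\mu\,\sup_{t\in I}\av{\abs\beta}.
\end{equation}
\end{lemma}

\begin{proof}
The identity follows from \eqref{eq:transport}, because $K\cdot\nabla\beta=0$. On the support of the integrands, $\abs x\ge5$ and $\abs{x-y}\le1$, so $(K(x)-K(y))\cdot\nabla G_0(x-y)$ is bounded. The estimates for $E$ and $P$ now follow from \eqref{eq:log-bound}. Integrating the identity over $I$ gives \eqref{eq:storage}.
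\end{proof}

\subsection{The two-point cell equation}

Write $a(x)=\mathsf a(\Omega(x))$ with $\mathsf a\in C_c^\infty(0,\infty)$, and set
\[
\alpha(x):=\mathsf a'(\Omega(x)).
\]
Fix a smooth radial cutoff $\eta$, equal to $1$ for $5\le\abs y\le8$ and supported in $4\le\abs y\le9$. Let
\[
H(x,y):=a(x)\eta(y)\bigl(\Gamma(x,y)-G_0(x-y)\bigr).
\]
This function is smooth, since the two logarithmic singularities cancel. The corrector is $q:=q_1+q_2+q_3$, where
\begin{equation}\label{eq:q-def}
\begin{aligned}
q_1(x,y)&:=\frac{a(x)(1-\eta(y))\Gamma(x,y)}{\Omega(x)-\Omega(y)},\\
q_2(x,y)&:=\frac{H(x,y)-H(y,x)}{2\bigl(\Omega(x)-\Omega(y)\bigr)},\\
q_3(x,y)&:=\frac12\left[\frac{a(x)-a(y)}{\Omega(x)-\Omega(y)}-\frac{\alpha(x)+\alpha(y)}2\right]G_0(x-y).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:q-regularity}
The function $q_1$ is smooth and supported in $6\le\abs x\le7$. For $\abs y\le A$ and $0\le i,j\le2$,
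\begin{equation}\label{eq:q1-bound}
\abs{\nabla_x^i\nabla_y^jq_1(x,y)}\lesssim\abs y^{5-j}.
\end{equation}
The functions $q_2$ and $q_3$ are supported in $4\le\abs x,\abs y\le9$. The first is smooth. The second is $C^1$, vanishes for $\abs{x-y}\ge1$, and satisfies
\begin{equation}\label{eq:q3-bound}
\abs{\nabla^2q_3(x,y)}\lesssim1+\abs{\log\abs{x-y}} .
\end{equation}
\end{lemma}

\begin{proof}
On the support of $a(x)(1-\eta(y))$, the radii $\abs x$ and $\abs y$ differ by at least one. Since
\[
\frac1{\Omega(x)-\Omega(y)}=\frac{\abs x^2\abs y^2}{\abs y^2-\abs x^2}
\]
and $\Gamma$ vanishes to third order at $y=0$, we obtain \eqref{eq:q1-bound}.

If $\abs x=\abs y$, a reflection exchanges $x$ and $y$, so $H(x,y)=H(y,x)$. The denominator of $q_2$ has a simple zero on this hypersurface, and hence $q_2$ is smooth.

Finally, the bracket in $q_3$ is a smooth symmetric function of $(\Omega(x),\Omega(y))$ that vanishes when the two arguments coincide. It therefore vanishes there to second order, which gives \eqref{eq:q3-bound}. The assertions about the supports follow from those of $a$, $\eta$, and $G_0$.
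\end{proof}

\begin{lemma}\label{lem:cell}
One has
\begin{equation}\label{eq:cell-one}
\cD q_1=-a(x)(1-\eta(y))S(x,y),
\end{equation}
and
\begin{equation}\label{eq:cell}
\avv{\cD q}+P[\alpha]=-\avv{a(x)S(x,y)} .
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from \eqref{eq:D-def} and $S=-\partial_\theta\Gamma$.

If $g$ is invariant under simultaneous rotations, its angular derivatives in $x$ and in $y$ are opposite. Exchanging the variables thus gives
\begin{equation}\label{eq:swap}
\avv{\partial_\theta g}=\tfrac12\avv{\partial_\theta\bigl[g(x,y)-g(y,x)\bigr]} .
\end{equation}
Taking $g=H$, we find $\avv{\cD q_2}=\avv{\partial_\theta H}$.

The kernel $\cD[G_0(x-y)]$ is symmetric, and $\cD$ annihilates functions of the two radii. Hence
\[
\avv{\cD q_3}+P[\alpha]
=\tfrac12\avv{\bigl(a(x)-a(y)\bigr)\partial_\theta G_0(x-y)}
\stackrel{\eqref{eq:swap}}{=}\avv{a(x)\partial_\theta G_0(x-y)} .
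\]
We may insert $\eta(y)$ in the last integral, since $\eta(y)=1$ on the support of its integrand. Adding the three contributions yields $\avv{a(x)\partial_\theta\Gamma}$, which proves \eqref{eq:cell}.
\end{proof}

\subsection{The corrected identity}

Define
\[
\cM(t):=\av W+E[\alpha]+\avv q,
\qquad
Y(t):=\av{a(x)x^{-2}} .
\]

\begin{proposition}\label{prop:corrected}
For almost every $t\in[0,T]$,
\begin{equation}\label{eq:corrected}
\abs{\frac{d\cM}{dt}-F[\alpha]-\im(QY)}\lesssim\mu\delta^3 .
\end{equation}
Moreover,
\begin{equation}\label{eq:M-Y-bounds}
\abs{\cM-\av W}\lesssim L\mu\delta^2,
\qquad
\abs Y+\abs{Y'}\lesssim\mu .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:transport}, \eqref{eq:radial}, \eqref{eq:energy-balance}, and \eqref{eq:cell},
\[
\frac{d\cM}{dt}-F[\alpha]-\im(QY)
=\sum_{i=1}^3\Bigl(\av{\ut\cdot\nabla\phi_i}+\av{\ut\cdot\nabla\phi_i^*}\Bigr),
\]
where
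\[
\phi_i(x):=\int q_i(x,y)\w(y)\,dy,
\qquad
\phi_i^*(y):=\int q_i(x,y)\w(x)\,dx .
\]
The five functions $\phi_1,\phi_2,\phi_3,\phi_2^*,\phi_3^*$ vanish on $D_2$. By Lemma~\ref{lem:q-regularity} and \eqref{eq:log-bound}, their norms in $W^{2,\infty}$ are $O(L\delta^2)$. For $\phi_1$, we use here that $\av{\abs x^5}\lesssim\delta^2$ by \eqref{eq:standing}. According to \eqref{eq:halo-test}, these five functions contribute $O(L\mu\delta^4)$.

The remaining function satisfies $\abs{\nabla^j\phi_1^*(y)}\lesssim\mu\abs y^{5-j}$ on $\overline{D_A}$ for $j=1,2$. By Lemma~\ref{lem:core}, it contributes $O(\mu\delta^3)$. This proves \eqref{eq:corrected}.

The bounds on $\phi_i$ give $\abs{\avv q}\lesssim L\mu\delta^2$, and \eqref{eq:energy-balance} gives $\abs{E[\alpha]}\lesssim L\mu^2$. Finally, $Y'=\av{(K+\ut)\cdot\nabla(ax^{-2})}$ is $O(\mu)$ by \eqref{eq:halo-test}.
\end{proof}

\section{Estimate for the flux of energy}\label{sec:flux}

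This section proves the following time-integrated bound.

\begin{proposition}\label{prop:flux}
For every time interval $I$ of length at most one,
\begin{equation}\label{eq:flux}
\abs{\int_IF[\alpha]\,dt}\lesssim\mu\,\delta^{3-\eps/4}.
\end{equation}
\end{proposition}

\subsection{The density of vorticity near a circle}

Fix a smooth radial cutoff $\chi$ with $0\le\chi\le1$, equal to $0$ on $D_2$ and to $1$ outside $D_3$. For $s\in[5,8]$ and $\delta^4\le h\le\delta$, define
\begin{equation}\label{eq:Lambda-def}
k_{s,h}(x):=\frac{\chi(x)}{\sqrt{(\abs x-s)^2+h^2}},
\qquad
\Lambda_h(s,t):=\delta^2+\av{k_{s,h}} .
\end{equation}
This quantity measures the radial density of vorticity near the circle $\abs x=s$, at all widths larger than $h$. Set
\[
d(x)=d_{s,h}(x):=\bigl\lvert\abs x-s\bigr\rvert+h .
\]
The circulation in $1\le\abs x\le3$ is at most $\delta^2$, and $d\ge2$ there. Therefore
\begin{equation}\label{eq:Lambda-controls}
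\int_{\abs x\ge1}\frac{\w(x)}{d(x)}\,dx\lesssim\Lambda_h(s,t).
\end{equation}

We will use the following elementary inequality twice. If $p\in\{0,2\}$, $\abs\Phi\le Md^{-p}$, and $\abs{\nabla\Phi}\le Md^{-p-1}$, then
\begin{equation}\label{eq:difference}
\frac{\abs{\Phi(x)-\Phi(y)}}{\abs{x-y}}\lesssim\frac M{d(x)^p\,d(y)}
\qquad\text{whenever }d(x)\le d(y).
\end{equation}
Indeed, $d$ is $1$-Lipschitz. If $\abs{x-y}\le d(y)/2$, then $d\ge d(y)/2$ on the segment $[x,y]$, and we use the bound on $\nabla\Phi$. Otherwise, we use the bound on $\Phi$.

\begin{lemma}\label{lem:selection}
Let $\delta^4\le h'\le h\le\delta$ and $[s-h,s+h]\subset[5,8]$. For each $t$, there is $s'$ with
\[
\abs{s'-s}\le h,
\qquad
\Lambda_{h'}(s',t)\le C_1L\,\Lambda_h(s,t),
\]
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
For every real $r$,
\[
\frac1{2h}\int_{s-h}^{s+h}\frac{ds'}{\abs{r-s'}+h'}
\lesssim\frac{1+\log(h/h')}{\abs{r-s}+h}.
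\]
To see this, distinguish the cases $\abs{r-s}\le2h$ and $\abs{r-s}>2h$. Setting $r=\abs x$ and integrating against $\chi\w$, we bound the mean of $\Lambda_{h'}(\cdot,t)$ over $[s-h,s+h]$ by $C_1L\Lambda_h(s,t)$.
\end{proof}

\begin{lemma}\label{lem:persistence}
One has
\begin{equation}\label{eq:Lambda-ODE}
\abs{\partial_t\Lambda_h(s,t)}\lesssim h^{-1}\Lambda_h(s,t)^2 .
\end{equation}
Consequently, there is $c_1>0$ such that $\Lambda_h(s,t_1)\le\lambda$ implies $\Lambda_h(s,t)\le2\lambda$ for $0\le t-t_1\le c_1h/\lambda$.
\end{lemma}

\begin{proof}
The function $k=k_{s,h}$ is radial and vanishes on $D_2$, so
\[
\partial_t\Lambda_h=\av{(v+b)\cdot\nabla k}.
\]
Also, $\abs{\nabla k}\lesssim d^{-2}$ and $\abs{\nabla^2k}\lesssim d^{-3}$. By \eqref{eq:b-bound} and \eqref{eq:Lambda-controls}, the contribution of $b$ is $O(\delta^2\Lambda_h/h)$, and $\delta^2\le\Lambda_h$. For $v$, we use \eqref{eq:symmetrization} and then \eqref{eq:difference} with $p=2$. Since $d\ge h$,
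\[
\abs{\av{v\cdot\nabla k}}
\lesssim\iint_{\abs x,\abs y\ge1}\frac{\w(x)\w(y)}{h\,d(x)d(y)}\,dx\,dy
\stackrel{\eqref{eq:Lambda-controls}}{\lesssim}\frac{\Lambda_h^2}h .
\]
The last assertion follows by integrating $\abs{\partial_t(1/\Lambda_h)}\lesssim1/h$.
\end{proof}

\subsection{The flux through a circle}

Set $h_*:=\delta^4$. Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $s\in[5,8]$ and a time interval $I$, define
\[
\beta_s(x):=\vartheta\Bigl(\frac{\abs x-s}{h_*}\Bigr),
\qquad
\cF_I(s):=\int_IF[\beta_s]\,dt .
\]

\begin{lemma}\label{lem:one-circle}
For $s\in[5,8]$,
\begin{equation}\label{eq:one-circle}
\abs{F[\beta_s]}\lesssim L\mu\,\Lambda_{h_*}(s,t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\beta=\beta_s$, $d=d_{s,h_*}$, and $\Lambda=\Lambda_{h_*}(s,t)$.

\smallskip
\noindent\emph{Step 1: pairs of points near the circle.}
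Let
\[
\cN:=\bigl\{(x,y):\abs{x-y}\le1,\ d(x)+d(y)\le\abs{x-y}+4h_*\bigr\}.
\]
This set contains every pair with $\abs{x-y}\le1$ for which the closed interval with endpoints $\abs x$ and $\abs y$ meets $[s,s+h_*]$. Both points of a pair in $\cN$ lie outside $D_3$.

We have $\abs{\beta(x)-\beta(y)}\lesssim\min(1,\abs{x-y}/h_*)$. Hence, for $\abs{x-y}\le1$,
\begin{equation}\label{eq:beta-bounds}
\frac{\abs{\beta(x)-\beta(y)}}{\abs{x-y}}\lesssim\frac{\mathbf 1_{\cN}(x,y)}{d(x)+d(y)},
\qquad
\abs{\nabla\beta(y)}\lesssim\frac{\mathbf 1_{\cN}(x,y)}{d(y)} .
\end{equation}
Furthermore, for every $y$,
\begin{equation}\label{eq:N-integral}
\int\mathbf 1_{\cN}(x,y)\frac{\w(x)}{\abs{x-y}}\,dx\lesssim\Lambda .
\end{equation}
Indeed, if $(x,y)\in\cN$ and $\abs{x-y}\ge h_*$, then $d(x)\le5\abs{x-y}$, and \eqref{eq:Lambda-controls} applies. The disc $\abs{x-y}\le h_*$ contributes $O(\delta^{-2}h_*)=O(\delta^2)$.

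\smallskip
\noindent\emph{Step 2: decomposition of the flux.}
Expanding \eqref{eq:EPF}, we get $2F[\beta]=F_1+F_2+F_3$, where
\[
\begin{aligned}
F_1&:=\av{\psi\,(v+b)\cdot\nabla\beta},\\
F_2&:=\avv{\beta(x)\bigl(b(x)-b(y)\bigr)\cdot\nabla G_0(x-y)},\\
F_3&:=\avv{\beta(x)\bigl(v(x)-v(y)\bigr)\cdot\nabla G_0(x-y)} .
\end{aligned}
\]
On the support of $\nabla\beta$, we have $\abs\psi\lesssim L\mu$ by \eqref{eq:log-bound}, and $\abs v+\abs b\lesssim\Lambda$ by \eqref{eq:N-integral} and \eqref{eq:b-bound}. Since $\av{\abs{\nabla\beta}}\lesssim\Lambda$, it follows that $\abs{F_1}\lesssim L\mu\Lambda^2$. Next, \eqref{eq:b-bound} gives $\abs{F_2}\lesssim\delta^2\mu^2\le\mu\Lambda^2$.

\smallskip
\noindent\emph{Step 3: the self-interaction.}
The identity $v\cdot\nabla\psi=0$ implies
\[
\avv{\beta(x)v(x)\cdot\nabla G_0(x-y)}
=\avv{\beta(y)v(y)\cdot\nabla G_0(x-y)}=0 .
\]
Thus $F_3=\av{v\cdot\Phi}$, with
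\[
\Phi(y):=\int\bigl(\beta(y)-\beta(x)\bigr)\nabla G_0(x-y)\,\w(x)\,dx .
\]
The field $\Phi$ vanishes on $D_3$. By \eqref{eq:beta-bounds} and \eqref{eq:Lambda-controls}, it satisfies $\abs\Phi\lesssim\Lambda$. The gradient of its kernel has an integrable singularity, so we may differentiate under the integral:
\[
\abs{\nabla\Phi(y)}
\stackrel{\eqref{eq:beta-bounds}}{\lesssim}
\frac1{d(y)}\int\mathbf 1_{\cN}(x,y)\frac{\w(x)}{\abs{x-y}}\,dx
\stackrel{\eqref{eq:N-integral}}{\lesssim}\frac\Lambda{d(y)} .
\]
We now use \eqref{eq:symmetrization} and then \eqref{eq:difference} with $p=0$:
\[
\abs{F_3}\lesssim\Lambda\iint_{\abs x,\abs y\ge1}\frac{\w(x)\w(y)}{\max(d(x),d(y))}\,dx\,dy
\stackrel{\eqref{eq:Lambda-controls}}{\lesssim}\mu\Lambda^2 .
\]
This proves \eqref{eq:one-circle}.
\end{proof}

\begin{lemma}\label{lem:two-circles}
Let $s,s'\in[5,8]$ and $h_*\le h\le\delta$, with $\abs{s-s'}\le h$. If $\abs I\le1$, then
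\begin{equation}\label{eq:two-circles}
\abs{\cF_I(s)-\cF_I(s')}\lesssim L\mu h\,\sup_{t\in I}\Lambda_h(s,t).
\end{equation}
\end{lemma}

\begin{proof}
The function $\beta_s-\beta_{s'}$ is bounded by one and supported where $\lvert\abs x-s\rvert\le2h$. There $k_{s,h}\ge1/(3h)$, so $\av{\abs{\beta_s-\beta_{s'}}}\le3h\Lambda_h(s,t)$. Apply \eqref{eq:storage}.
\end{proof}

\subsection{Induction on scales}

Set
\[
J:=\lceil24/\eps\rceil,
\qquad
\kappa:=\delta^{-3/J}\le\delta^{-\eps/8},
\qquad
h_j:=\delta\kappa^{-j}\quad(0\le j\le J).
\]
Thus $h_0=\delta$ and $h_J=h_*$. We take $\delta$ small enough that $J\delta\le1$.

\begin{lemma}\label{lem:induction}
Let $0\le j\le J$, $\dist(s,[6,7])\le j\delta$, and $\abs I\le1$. If $\Lambda_{h_j}(s,t)\le\lambda$ for all $t\in I$, then
\begin{equation}\label{eq:induction}
\abs{\cF_I(s)}\lesssim L^C\kappa\,\mu\lambda\bigl(\lambda\abs I+h_j\bigr).
\end{equation}
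\end{lemma}

The essential point is that $\kappa$ appears only to the first power, regardless of the number of steps.

\begin{proof}
We use downward induction on $j$. The constants and the power of $L$ may increase at each step, and the number of steps depends only on $\eps$. For $j=J$, the estimate follows from Lemma~\ref{lem:one-circle}.

Assume the result for $j+1$, and put $\lambda':=C_1L\lambda$. Divide $I$ into $N$ subintervals of length at most $c_1h_{j+1}/\lambda'$, where
\begin{equation}\label{eq:number}
N\lesssim1+\frac{L\lambda\abs I}{h_{j+1}} .
\end{equation}
Let $I'$ be one of them. Lemma~\ref{lem:selection}, applied at the initial time of $I'$, gives a radius $s'$ such that $\abs{s'-s}\le h_j\le\delta$ and $\Lambda_{h_{j+1}}(s',\cdot)\le\lambda'$ at that time. By Lemma~\ref{lem:persistence}, $\Lambda_{h_{j+1}}(s',t)\le2\lambda'$ throughout $I'$.

We apply the induction hypothesis to $s'$, and Lemma~\ref{lem:two-circles} to the pair $s,s'$. Since $\kappa h_{j+1}=h_j$,
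\[
\begin{aligned}
\abs{\cF_{I'}(s)}
&\lesssim L^C\kappa\,\mu\lambda\bigl(\lambda\abs{I'}+h_{j+1}\bigr)+L\mu h_j\lambda\\
&\lesssim L^C\mu\lambda\bigl(\kappa\lambda\abs{I'}+h_j\bigr).
\end{aligned}
\]
Now sum over the subintervals. By \eqref{eq:number}, $Nh_j\lesssim h_j+L\kappa\lambda\abs I$, and \eqref{eq:induction} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Let $t_1$ be the initial time of $I$. At the largest width, we always have
\[
\Lambda_\delta(s,t)\le\delta^2+\mu/\delta\le2\delta .
\]
Hence \eqref{eq:Lambda-ODE} gives $\abs{\partial_t\Lambda_\delta}\lesssim\Lambda_\delta$, and therefore $\Lambda_\delta(s,t)\le C\Lambda_\delta(s,t_1)$ on $I$. Apply Lemma~\ref{lem:induction} with $j=0$ and $\lambda=C\Lambda_\delta(s,t_1)\lesssim\delta$. We obtain
\[
\abs{\cF_I(s)}\lesssim L^C\kappa\,\mu\delta\,\Lambda_\delta(s,t_1),
\qquad 6\le s\le7 .
\]
By \eqref{eq:Lambda-def}, the integral of $\Lambda_\delta(\cdot,t_1)$ over $[6,7]$ is $O(\delta^2+L\mu)=O(L\delta^2)$. Thus
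\begin{equation}\label{eq:mean-flux}
\int_6^7\abs{\cF_I(s)}\,ds\lesssim L^C\kappa\,\mu\delta^3\lesssim\mu\delta^{3-\eps/4}.
\end{equation}

It remains to write $\alpha$ as a superposition of the functions $\beta_s$. Let $\alpha'$ denote its radial derivative, and set
\[
\widetilde\alpha(x):=\int_6^7\alpha'(s)\beta_s(x)\,ds .
\]
By linearity and \eqref{eq:mean-flux}, the bound \eqref{eq:flux} holds for $\widetilde\alpha$. Replacing $\beta_s$ by $\mathbf 1_{\{\abs x>s\}}$ in this formula gives $\alpha$. Therefore $\alpha-\widetilde\alpha$ is $O(h_*)$, and it vanishes on $D_5$. By \eqref{eq:storage}, its time-integrated flux is $O(L\mu^2\delta^4)$. This proves \eqref{eq:flux}.
\end{proof}

\section{Iteration and proof of the main theorem}\label{sec:closure}

\subsection{Decay of the exterior circulation}

We first record how the hypothesis on the quadrupole is used. If $\abs I\le1$ and $Z$ is a Lipschitz function of time, an integration by parts and \eqref{eq:Q-rescaled} give
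\begin{equation}\label{eq:Q-parts}
\abs{\int_IQZ\,dt}\le B\delta^\gamma\bigl(\|Z\|_{L^\infty(I)}+\|Z'\|_{L^\infty(I)}\bigr).
\end{equation}

\begin{proposition}\label{prop:step}
Assume \eqref{eq:standing} on $[0,T]$, with $T\le\delta^{\eps-\gamma}$. If $\delta$ is sufficiently small, then
\begin{equation}\label{eq:step}
\int_{\abs x\ge8}\w(x,t)\,dx\le\delta^{\eps/2}\mu,
\qquad 0\le t\le T.
\end{equation}
If, in addition, $\mu=\delta^8$, then $\supp\w(t)\subset D_7$ for $0\le t\le T$.
\end{proposition}

\begin{proof}
\noindent\emph{The circulation.}
Divide $[0,t]$ into at most $T+1$ intervals of length at most one. On each of them, integrate \eqref{eq:corrected}, using \eqref{eq:flux} and \eqref{eq:Q-parts} with $Z=Y$. Since $\av W=0$ initially, \eqref{eq:M-Y-bounds} yields
\[
\av W(t)\lesssim L\mu\delta^2+(T+1)\,\mu\bigl(\delta^{3-\eps/4}+\delta^\gamma\bigr)
\lesssim\mu\delta^{3\eps/4}.
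\]
Here we used $\gamma\le3$. This implies \eqref{eq:step} for small $\delta$.

\smallskip
\noindent\emph{The support.}
Suppose that $\mu=\delta^8$, and let $X(t)$ be a particle trajectory starting in $\supp\w_0$. Recall that $\phi_1(x,t)=\int q_1(x,y)\w(y,t)\,dy$ is $O(\delta^2)$, together with its spatial gradient. Set $Z(t):=a(X(t))X(t)^{-2}$. By \eqref{eq:radial} and \eqref{eq:cell-one},
\[
\begin{aligned}
\frac d{dt}\bigl[W(X)+\phi_1(X,t)\bigr]
={}&\im(QZ)+a(X)\int\eta(y)S(X,y)\w(y)\,dy\\
&+\ut(X)\cdot\nabla\phi_1(X,t)
+\int\ut(y)\cdot\nabla_yq_1(X,y)\,\w(y)\,dy .
\end{aligned}
\]
The right-hand side vanishes unless $6\le\abs X\le7$. In this annulus, the second estimate in \eqref{eq:log-bound} gives
\[
\abs{v(X)}+\int\eta(y)\abs{S(X,y)}\w(y)\,dy\lesssim\frac{\mu^{1/2}}\delta=\delta^3 .
\]
In particular, $\abs{\ut(X)}\lesssim\delta^2$ there, and $\abs Z+\abs{Z'}\lesssim1$. The second term on the right is thus $O(\delta^3)$, and the third is $O(\delta^4)$. The last one is $O(\delta^3)$ by \eqref{eq:q1-bound} and Lemma~\ref{lem:core}.

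Integrating in time and using \eqref{eq:Q-parts}, we obtain
\[
W(X(t))\lesssim\delta^2+(T+1)\delta^\gamma\lesssim\delta^\eps .
\]
For small $\delta$, this gives $W(X(t))<1$, and hence $\abs{X(t)}<7$. The support of $\w(t)$ is the image of $\supp\w_0$ under the flow, so the assertion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rescaled}}\label{sec:iteration}

\begin{proof}
Set
\[
n:=\lceil12/\eps\rceil,
\qquad
A:=8^{n+1},
\qquad
\mu_j:=\max\bigl(\delta^{2+j\eps/2},\delta^8\bigr)\quad(0\le j\le n).
\]
Then $\mu_0=\delta^2$ and $\mu_n=\delta^8$. Let $T$ be the largest time in $[0,\delta^{\eps-\gamma}]$ such that $\supp\w(t)\subset\overline{D_A}$ on $[0,T]$.

For $\varrho=8^j$ with $0\le j\le n$, the dilated function
\[
\w^\varrho(x,t):=\varrho^2\w(\varrho x,\varrho^2t)
\]
solves \eqref{eq:rescaled} and is initially supported in $D_1$. It satisfies \eqref{eq:normalization} and \eqref{eq:Q-rescaled} with the same $\delta$, and with $B$ replaced by $A^2B$. Its support stays in $\overline{D_A}$ on $[0,T/\varrho^2]$.

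We claim that
\begin{equation}\label{eq:iteration}
\int_{\abs x\ge8^j}\w(x,t)\,dx\le\mu_j,
\qquad 0\le t\le T,\quad0\le j\le n.
\end{equation}
For $j=0$, this is Chebyshev's inequality. If it holds for some $j<n$, then $\w^\varrho$, with $\varrho=8^j$, satisfies \eqref{eq:standing} with $\mu=\mu_j$. Estimate \eqref{eq:step} then gives the claim for $j+1$.

We now apply the last assertion of Proposition~\ref{prop:step} with $\varrho=8^n$. It shows that $\supp\w(t)\subset D_{7A/8}$ on $[0,T]$. The velocity is bounded, so the radius of the support is continuous in time. By the maximality of $T$, we conclude that $T=\delta^{\eps-\gamma}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let $\w$ solve \eqref{eq:Euler}. For large $R$, define
\[
\widetilde\w(x,t):=\frac{R^2}m\,\w\Bigl(c+Rx,\frac{2\pi R^2}m\,t\Bigr),
\qquad
\delta:=\frac1R\sqrt{\frac{\mathcal I}m}\,.
\]
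Then $\widetilde\w$ solves \eqref{eq:rescaled} and is initially supported in $D_1$. It satisfies \eqref{eq:normalization} with a constant $B$ independent of $R$. For $0\le t\le t'\le t+1$, its quadrupole moment $\widetilde Q$ obeys
\[
\abs{\int_t^{t'}\widetilde Q\,d\tau}
\stackrel{\eqref{eq:Q-hyp}}{\le}
\frac{C_0}{2\pi R^4}\Bigl(1+\frac{2\pi R^2}m\Bigr)^\sigma
\le B\delta^{4-2\sigma},
\]
after increasing $B$. Hence \eqref{eq:Q-rescaled} holds with $\gamma=4-2\sigma\in[2,3]$.

Let $\eps'\in(0,1)$. By Theorem~\ref{thm:rescaled}, there are positive constants $A$ and $c_2$ such that, for all large $R$,
\[
\cR(t)\le AR
\qquad\text{for }0\le t\le c_2R^{6-2\sigma-\eps'} .
\]
For large $t$, choose $R$ so that $t=c_2R^{6-2\sigma-\eps'}$. Taking $\eps'$ small in terms of $\eps$ gives \eqref{eq:main}. On bounded time intervals, the estimate follows from the boundedness of $u$.

Finally, suppose that $\w_0$ is invariant under a rotation by $2\pi/k$, with $k\ge3$. The center of this rotation is $c$, and the symmetry persists by uniqueness. Changing variables in the definition of $Q$ gives $Q(t)=e^{4\pi i/k}Q(t)$, so $Q\equiv0$. Thus \eqref{eq:Q-hyp} holds with $\sigma=\frac12$, and \eqref{eq:main-sym} follows.
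\end{proof}

\end{document}
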